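\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{Const}[subsection]{Construction}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{{\bf S}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\rMU}{\widetilde{\mathrm{MU}}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\title{The asymptotic commutativity of truncated Moore spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

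\begin{document}

\begin{abstract}
Fix any prime $p$ and a constant $C \geq 2p-2$. We prove that the largest $n$ for which the Postnikov section $\tau_{\leq Ck}(\Sp/p^k)$ admits an $\E_n$-ring structure is $2k - o(k)$. The same formula holds for $\E_n$-structures on the Moore spectrum itself through any fixed arity $J \geq p$. In these ranges this doubles the commutativity supplied by Burklund's theorem at odd primes, and triples it at the prime $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Discussion of the problem and Introduction.}

\noindent
Let us start by recalling what is known about products on the Moore spectrum $\Sp/p^k$. Bhattacharya \cite{Bh} showed that any prescribed amount of associativity is available once $k$ is large. Bhattacharya and Kitchloo \cite{BhK}, \cite{BhK2} proved the $p$-local stable Adams conjecture with this question in mind. Viewing the Moore spectrum as a Thom spectrum over the circle, they deduced that $\Sp/p^k$ has an $\mathbb A_{p^k-1}$-structure when $p$ is odd. Burklund \cite{Bu} then discovered that Moore spectra are also highly commutative: $\Sp/p^k$ is an $\E_n$-ring for
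\[ n \leq k-1 \quad (p \mbox{ odd}), \qquad\qquad n \leq \tfrac{2}{3}k - 1 \quad (p=2). \]
He suspected that the first bound is sharp, and that the second can be improved to $k - O(1)$.

\medskip
\noindent
We determine the true rate of growth in every bounded arity, and in every range of degrees that is linear in $k$. It is $2k$ at every prime.

\begin{thm*} (see Theorems \ref{main} and \ref{upper})

\noindent
Let $p$ be any prime. Fix real numbers $\epsilon, C > 0$ and an integer $J \geq 1$.

\smallskip
\noindent
{\bf (1)} For all sufficiently large $k$ and all $n \leq (2-\epsilon)k$, the spectrum $\tau_{\leq Ck}(\Sp/p^k)$ admits an $\E_n$-ring structure, and $\Sp/p^k$ admits an $\E_n$-structure through arity $J$ (see definition \ref{arity}).

\smallskip
\noindent
{\bf (2)} For all $k \geq 1$ and $D \geq 2k(p-1)$, the spectrum $\tau_{\leq D}(\Sp/p^k)$ admits no $\E_{2k+1}$-ring structure, and $\Sp/p^k$ admits no $\E_{2k+1}$-structure through arity $p$.
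\end{thm*}

\noindent
In particular, no obstruction of bounded arity, and no obstruction lying in a linear range of stems, can show that Burklund's bounds are sharp. Part {\bf (1)} comes from a universal statement (theorem \ref{strictthm}) that applies to $p^k$ times any element in $\pi_0$ of any $p$-local $\E_\infty$-ring.

\medskip
\noindent
We should be clear about what is not proved. We do not construct a full $\E_n$-structure on the untruncated spectrum $\Sp/p^k$ for $n$ close to $2k$. Our error term $o(k)$ depends on $C$ and $J$, and our method does not control that dependence. The error term is also not explicit, since it comes from the nilpotence theorem.

\bigskip
\noindent
{\bf Summary of the key ideas in this article:}

\noindent
An $\E_{n+1}$-map out of the polynomial algebra $\Sp[t]$ that sends $t$ to $p^k$ gives an $\E_n$-structure on the quotient by $p^k$. We build such a map one weight at a time. We take the target to be the free $\E_\infty$-ring on a class $y$, and we send $t$ to $p^k y$. The advantage of this target is that it has endomorphisms $y \mapsto p^c y$, which make any given obstruction highly divisible. An obstruction of order $p^c$ can therefore be removed by increasing $k$ by roughly $c$.

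\smallskip
\noindent
So the task is to prove that each obstruction has order $p^{o(n)}$ as soon as $k \geq n/2$. There are two steps. First, we resolve the obstruction groups by Thom spectra of negative representations over classifying spaces of finite groups (lemma \ref{Y}). Adams operations on complex cobordism and the nilpotence theorem show that, up to groups of exponent $p^{o(n)}$, these obstruction groups are detected by complex K-theory (theorem \ref{Thom}). Second, Adams operations on K-theory reduce the K-theoretic obstruction to a single character value on a cycle of length $p^a$. We evaluate it through a congruence satisfied by every $\E_{2m}$-map of $p$-complete $\E_\infty$-algebras over K-theory (theorem \ref{congruence}):
\[ f(\varphi^a z) \equiv \varphi f(\varphi^{a-1}z) \mod p^{ma}, \]
where $\varphi$ is the $K(1)$-local Frobenius. For the element $p^k y$, the resulting condition is implied by the inequality $kp^{a-1} \geq ma$. This holds for every $a$ when $k \geq m$, which accounts for the number $2k$.

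\bigskip
\noindent
{\bf General remarks about the article:}

\noindent
Section \ref{review} sets up the obstruction theory. Sections \ref{thom} and \ref{frob} carry out the two steps above, and Section \ref{moore} assembles them. The non-existence statement is proved in the appendix. All spectra are $p$-local, and we suppress $\Sigma^\infty$ where convenient.

\smallskip
\noindent
Several of the ideas we use are due to others. Building multiplications on quotients weight by weight is Burklund's method \cite{Bu}. Section \ref{thom} adapts to Thom spectra his proof that torsion exponents in the stable stems grow sublinearly \cite{Bu2}. The congruence of Section \ref{frob} rests on Rezk's formula for the logarithm \cite{Re}.

\section{Review of graded $\E_n$-algebras and their cells.} \label{review}

\noindent
We work with non-negatively graded spectra under Day convolution, and refer to the grading as the {\em weight}. Given a graded spectrum $R$, we write $R_{\leq j}$ for the result of replacing all weights above $j$ by zero. This is a symmetric monoidal localization. Two graded $\E_\infty$-rings will be used throughout:
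\[ P = \Sp[t] = \bigoplus_{j \geq 0} \Sp, \qquad\qquad F = \bigoplus_{j \geq 0} \Sigma^\infty_+ B\Sigma_j. \]
The first is the monoid ring of the natural numbers. The second is free on a class $y$ of degree $0$ and weight $1$. There is an $\E_\infty$-map $F \to P$ sending $y$ to $t$. We write $\rb$ for the reduced real permutation representation of $\Sigma_j$, which has dimension $j-1$.

\begin{defn} \label{strict} (Strict elements)

\noindent
Let $R$ be a graded $\E_\infty$-ring. A class $x \in \pi_0 R_1$ is $\E_n$-strict through weight $J$ if there is a map of graded $\E_n$-algebras $P \to R_{\leq J}$ sending $t$ to $x$. For an ungraded $\E_\infty$-ring $T$ and $x \in \pi_0 T$, we apply this definition to the class $xs$ in the graded ring $T[s] = T \otimes P$.
\end{defn}

\begin{defn} \label{arity} (Structures through arity $J$)

\noindent
Identify filtered spectra with graded $\Sp[s]$-modules. The cofiber of $p^k s$ is then the filtered spectrum
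\[ \Sp \lra \Sp/p^k = \Sp/p^k = \cdots. \]
An $\E_n$-structure on $\Sp/p^k$ through arity $J$ is an $\E_n$-$\Sp[s]$-algebra structure, with the evident unit, on the truncation of this object at weight $J$.
\end{defn}

\noindent
Such a structure records the operations on at most $J$ elements of $\Sp/p^k$ and all coherences among them. This filtered object is the one used in Burklund's obstruction theory (\cite{Bu}, Section 2).

\begin{remark} \label{quotient}
Suppose we are given an $\E_{n+1}$-map from $P$ to an $\E_\infty$-ring $R$, in the graded, the truncated or the ungraded setting, and let $x$ be the image of $t$. Together with the augmentation $t \mapsto 0$, it gives two maps of $\E_{n+1}$-$R$-algebras $R \otimes P \to R$. By Dunn additivity \cite{Lu}, the relative tensor product $R \otimes_{R \otimes P} R$ is an $\E_n$-$R$-algebra. Its underlying module is the cofiber of $x$.
\end{remark}

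\noindent
We now recall the standard cell decomposition of a graded $\E_n$-algebra. See \cite{GKR} and the appendix of \cite{Bu}, and see \cite{BM} for the relation between indecomposables and iterated bar constructions.

\begin{Const} \label{cells} (Skeleta and obstructions)

\noindent
Let $A$ be a graded $\E_n$-algebra with $A_0 = \Sp$, and let $j \geq 2$. Applying the left adjoint of truncation to $A_{\leq j-1}$ gives a map $A^{<j} \to A$ that is an equivalence in weights less than $j$. In weight $j$ one has a natural cofiber sequence
\[ \Sigma^{-1} Q_j(A) \lra (A^{<j})_j \lra A_j \lra Q_j(A). \]
Here $Q_j(A)$ is the weight $j$ part of the $\E_n$-indecomposables $\Sigma^{-n}\mathrm{Bar}^n A$, and the last map is the suspension map into the $n$-fold bar construction. Through weight $j$, the algebra $A$ is obtained from $A^{<j}$ by attaching an $\E_n$-cell along the first map.

\smallskip
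\noindent
An $\E_n$-map $f : A \to R_{\leq j-1}$ is adjoint to a map $A^{<j} \to R$. Hence extensions of $f$ to $R_{\leq j}$ correspond to extensions of $(A^{<j})_j \to R_j$ over $A_j$. The only obstruction to the existence of an extension is the composite
\[ o(f) : \Sigma^{-1}Q_j(A) \lra (A^{<j})_j \lra R_j, \]
which is natural in $A$ and in $R$.
\end{Const}

\noindent
For an augmented $\E_\infty$-algebra, $\mathrm{Bar}^n$ is the tensor with the pointed space $S^n$. The tensors of $F$ and $P$ with a pointed simplicial set $X$ are given in weight $j$ by $(X^{\wedge j})_{h\Sigma_j}$ and $X^{\wedge j}/\Sigma_j$ respectively, and the suspension map is induced by the diagonal. Setting $U = n\rb$, with unit sphere $S(U)$, we find
\begin{equation} \label{QPF}
\begin{aligned}
Q_j(F) &= (S^U)_{h\Sigma_j}, & \qquad (F^{<j})_j &= \Sigma^\infty_+ S(U)_{h\Sigma_j}, \\
Q_j(P) &= S^U/\Sigma_j, & (P^{<j})_j &= \Sigma^\infty_+ S(U)/\Sigma_j,
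\end{aligned}
\end{equation}
and $F \to P$ induces the projection from homotopy orbits to orbits. Thus an $\E_n$-map $f : P \to R_{\leq j-1}$ determines a class
\begin{equation} \label{g} g \in R_j^0(S(U)/\Sigma_j), \end{equation}
and $o(f)$ is the class of $g$ modulo constants.

\medskip
\noindent
Next we replace $S^U/\Sigma_j$ by the orbits of a free action. Write $U = W \oplus \rb$, where $W = (n-1)\rb$ is the space of $j$-tuples of points in $\R^{n-1}$ modulo translation. For a partition $\pi$ of $\{1, \ldots, j\}$, let $W_\pi \subseteq W$ be the subspace of tuples that are constant on the blocks of $\pi$. Define
\[ Z = \bigcup_{\pi \ \mathrm{not \ discrete}} S^{W_\pi \oplus \rb} \ \subset \ S^U, \qquad\qquad Y = S^U/Z. \]

\begin{lemma} \label{Y}
Let $n, j \geq 2$.

\smallskip
\noindent
{\bf (1)} $Y$ is a finite $\Sigma_j$-complex that is free away from the basepoint, and the projection induces an equivalence $Q_j(P) \simeq Y/\Sigma_j \simeq Y_{h\Sigma_j}$.

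\smallskip
\noindent
{\bf (2)} Up to equivariant equivalence, $Y$ has a filtration whose bottom stage is $S^U$ and whose $i$-th quotient, for $1 \leq i < j$, is a wedge of spheres $\Sigma^i S^{W_\pi \oplus \rb}$. The wedge summands are indexed by a finite $\Sigma_j$-set that does not depend on $n$.
\end{lemma}

\begin{proof}
Freeness is clear. For {\bf (1)} it remains to see that $Z/\Sigma_j$ is contractible. Filter $Z$ by the number $r < j$ of distinct points in $\R^{n-1}$. The open stratum belonging to a partition $\pi$ with $r$ blocks is $W_\pi^{\circ} \times \rb$, where $W^\circ_\pi$ is open in $W_\pi$. The Young subgroup $\Sigma_\pi$ acts trivially on the first factor. Recording the mean of each block and the gaps between its consecutive points gives
\[ \rb/\Sigma_\pi \cong \rb^{\,\Sigma_\pi} \times [0,\infty)^{j-r}. \]
The rest of the stabilizer of $\pi$ permutes the coordinates of the last factor. Since $j - r > 0$, translation along $(1, \ldots, 1)$ contracts the one-point compactification equivariantly. All filtration quotients of $Z/\Sigma_j$ are therefore contractible.

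\smallskip
\noindent
For {\bf (2)}, the spheres that cover $Z$ are closed under intersection, so $Z$ is their homotopy colimit. Filter it by skeleta and pass to the mapping cone of $Z \to S^U$. The $i$-th quotient is indexed by the chains of $i$ distinct non-discrete partitions, and $\pi$ is the coarsest member of the chain.
\end{proof}

\section{Thom spectra over classifying spaces and Adams operations.} \label{thom}

\noindent
Let $G$ be a finite group and $V$ a real representation of $G$. In this section we show that the homotopy of the Thom spectrum $BG^{-V}$ in degrees close to zero has small exponent, apart from a contribution of K-theory in degree $-1$. We need the following form of the nilpotence theorem.

\begin{thm} (\cite{DHS}, Hopkins--Smith; see \cite{Ma}) \label{nilp}
Let $I$ be the fiber of the unit $\Sp \to \MU$. There is a function $h(N) = o(N)$ such that the map $I^{\otimes h(N)} \otimes \tau_{\leq N}\Sp \to \tau_{\leq N}\Sp$ is null.
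\end{thm}

\noindent
Suppose $X$ is $(-d)$-connective. Then $\pi_i X = \pi_i(X \otimes \tau_{\leq d+i}\Sp)$, and so every element of $\pi_i X$ of Adams--Novikov filtration at least $h(d+i)$ is zero.

\medskip
\noindent
Until theorem \ref{Thom} we assume that $G$ is a $p$-group. The word {\em bounded} will mean bounded in terms of $G$ alone.

\begin{defn} \label{eps} (The elements $\varepsilon_H$)

\noindent
For $H \subseteq G$, let $\varepsilon_H$ be the element of the Burnside ring of $H$ with mark $|H|$ at $H$ and mark $0$ at every proper subgroup (see \cite{tD}). It restricts to zero on proper subgroups, and so it annihilates everything induced from them. Comparing marks shows that
\begin{equation} \label{burnside}
\varepsilon_H^2 = |H| \, \varepsilon_H, \qquad\qquad |G| = \sum_{(H)} \, [G : N_G H] \, \tr_H^G \varepsilon_H,
\end{equation}
where the sum is over conjugacy classes. The Burnside ring acts on the homotopy orbits of any spectrum with an $H$-action.
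\end{defn}

\begin{defn} \label{zeta} (The operator $\zeta$ and its exponents)

\noindent
Set $\lambda = 1 + p^2|G|$ and $\ell = \lambda^2$, and let $\psi^\ell$ be the Adams operation on $\MU$. Define $\zeta = \lambda^{-t}\psi^\ell$ on $\MU_t(X)$, and similarly in cohomology. The operator $\zeta$ is multiplicative and $\MU_*$-linear. It acts on $\rMU_*(S^w)$ by the scalar $\lambda^{-w}$, and sends the first Chern class $x$ of a line bundle to $[\ell](x)$.

\smallskip
\noindent
We say that a module with an action of $\zeta$ has exponents in an interval if it is killed by an operator
\[ p^b \, (\zeta - \lambda^{-w_1}) \cdots (\zeta - \lambda^{-w_c}), \]
where $b$ and $c$ are bounded and the integers $w_i$ lie in that interval. This property passes to submodules, quotients and extensions.
\end{defn}

\noindent
The operator $\zeta$ is induced by the automorphism $[\ell]$ of formal groups, which commutes with all isomorphisms. It is therefore a natural automorphism of the identity functor of $\MU_*\MU$-comodules (compare \cite{Bu2}, Section 2). Its actions through the two variables of $\Ext$ then agree, so that for every comodule $M$:
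\begin{equation} \label{central}
\zeta_M \mbox{ induces multiplication by } \lambda^{-t} \mbox{ on } \Ext^{s,t}_{\MU_*\MU}(\MU_*, M).
\end{equation}

\begin{lemma} \label{thomiso}
Let $A \subseteq G$ be abelian, and let $V$ be a sum of nontrivial complex characters $\chi_i$. The Thom isomorphism between $\MU_*(BA^{-V})$ and $\MU_*(BA)$ commutes with $\zeta$ up to cap product with a unit $u \in \MU^0(BA)$. Moreover, $u-1$ lies in the ideal generated by the classes $\tr_{\ker \chi_i}^A(1)$.
\end{lemma}

\begin{proof}
Let $x_i = c_1(\chi_i)$. Then $\zeta$ multiplies the Thom class of $V$ by $\prod_i [\ell](x_i)/x_i$. The order $q$ of $\chi_i$ divides $\ell - 1$, so $[\ell](x) \equiv x$ modulo $[q](x)$. Hence $[\ell](x_i)/x_i - 1$ is a multiple of $[q](x_i)/x_i$. The latter class is the transfer of $1$ from $\ker \chi_i$ (\cite{Qu}, Section 4).
\end{proof}

\noindent
Fix a homogeneous element $v \in \MU_*$ that is not divisible by $p$. For an $\MU_*$-module $N$, let $N^{(v)}$ denote the submodule of elements killed by a power of $p$ and by a power of $v$. None of the bounds below depends on $v$.

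\begin{lemma} \label{abelian}
Let $A \subseteq G$ be abelian and nontrivial. Then $\rMU_*(BA)$ has exponents in $[-|G|, -1]$, and $\rMU_*(BA)^{(v)}$ has exponents in $[-|G|,-2]$.
\end{lemma}

\begin{proof}
First let $A = C$ be cyclic of order $q$, with a faithful character $L$, and set $M = \rMU_*(BC)$. This module is concentrated in odd degrees, and is generated by the classes of the lens spaces $S(rL)/C$ \cite{CF}. Under the Thom isomorphism such a class corresponds to the Hurewicz image of the Pontryagin--Thom map $S^{-1} \to BC^{-rL}$, on which $\zeta$ acts by $\lambda$. Cap product with $\tr_1^C(1)$ factors through the homology of a point, so it vanishes in odd degrees. By lemma \ref{thomiso}, $\zeta$ acts on $M$ by $\lambda$. Equivalently, it acts on $\Sigma M$ by the identity.

\smallskip
\noindent
The cofiber sequence $BC \to \C P^\infty \to (\C P^\infty)^{L^q}$ gives a free resolution
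\[ 0 \lra M_1 \lra M_0 \lra \Sigma M \lra 0. \]
It follows that $M^{(v)} = 0$. Indeed, suppose that $p^r z$ and $v^r z$ lie in $M_1$ for some $z \in M_0$. Since $v$ acts injectively on $M_1/p^r$, we get $p^r z \in p^r M_1$, and hence $z \in M_1$.

\smallskip
\noindent
In general $BA$ is stably a bounded wedge of smash products $BC_1 \wedge \cdots \wedge BC_r$, with $1 \leq r < |G|$. We show by induction that the homology of such a product has exponents in $[-r,-1]$, and that its submodule $(\,\cdot\,)^{(v)}$ has exponents in $[-r,-2]$. Let $N$ be the reduced homology of a product $X$ with $r-1$ factors. The resolution above gives a $\zeta$-equivariant exact sequence
\[ 0 \lra M \otimes_{\MU_*} N \lra \rMU_*(BC \wedge X) \lra \Tor_1^{\MU_*}(\Sigma M, N) \lra 0. \]
On the left $\zeta$ acts as $\lambda \otimes \zeta$, which lowers the exponents of $N$ by one. On the right it acts as $\Tor_1(1, \zeta)$, which preserves them. This proves the first assertion. The right hand term is the kernel of $M_1 \otimes N \to M_0 \otimes N$. Since $M_0$ and $M_1$ are free, its submodule $(\,\cdot\,)^{(v)}$ is $\Tor_1(\Sigma M, N^{(v)})$. This proves the second.
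\end{proof}

\begin{lemma} \label{exponents}
Let $V$ be a real representation of $G$ of dimension $d \geq 1$. Then $\MU_*(BG^{-V})$ has exponents in $[-d-|G|, -1]$. If $d \geq 2$, then $\MU_*(BG^{-V})^{(v)}$ has exponents in $[-d-|G|,-2]$.
\end{lemma}

\begin{proof}
By equation \ref{burnside}, the transfers define a map from $\MU_*(BG^{-V})$ to the sum of the modules $N_H = \varepsilon_H \MU_*(BH^{-V})$, with kernel killed by $|G|$. So it is enough to prove both assertions for each $N_H$. Notice that $\varepsilon_H$ acts on $N_H$ as the scalar $|H|$. If $H$ is trivial, the only exponent is $-d$.

\smallskip
\noindent
Suppose $H$ is not abelian. Let $X$ be the flag manifold of a faithful unitary representation. Its isotropy groups are abelian, hence proper. Induction over an equivariant cell structure shows that a bounded power of $\varepsilon_H$ kills the homology of $(X_+ \wedge S^{-V})_{hH}$. This homology surjects onto $\MU_*(BH^{-V})$ by the projective bundle theorem. So $N_H$ is killed by a bounded power of $p$.

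\smallskip
\noindent
Finally, suppose $H$ is abelian and nontrivial. Write $V = \R^e \oplus V_0 \oplus V_1$, where $H$ acts trivially on $\R^e$, the representation $V_0$ is a sum of distinct nontrivial real characters, and $V_1$ is a sum of nontrivial complex characters. The fiber of the Euler map
\[ BH^{-V} \lra \Sigma^{-e} BH^{-V_1} \]
is $(S(V_0)_+ \wedge S^{-V})_{hH}$. The sphere $S(V_0)$ has bounded dimension and proper isotropy. Hence $N_H$ maps to $\Sigma^{-e}\varepsilon_H \MU_*(BH^{-V_1})$ with kernel killed by a bounded power of $p$. By lemma \ref{thomiso}, the module $\varepsilon_H \MU_*(BH^{-V_1})$ is $\zeta$-equivariantly isomorphic to $\varepsilon_H \MU_*(BH)$. The latter is torsion, because $\varepsilon_H$ kills the class of a point. It is therefore a submodule of $\rMU_*(BH)$, and lemma \ref{abelian} applies. The desuspension lowers exponents by $e$, and $0 \leq e \leq d$.
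\end{proof}

\begin{thm} \label{Thom}
Let $G$ be any finite group and fix $i \geq -1$. There is a function $\eta(d) = o(d)$ with the following properties for all real representations $V$ of $G$ of dimension at most $d$.

\smallskip
\noindent
{\bf (1)} If $i \geq 0$ and $V \neq 0$, then $p^{\eta(d)}$ kills $\pi_i (BG^{-V})$.

\smallskip
\noindent
{\bf (2)} If $i = -1$ and $\dim V \geq 2$, then $p^{\eta(d)}$ kills the kernel of the Hurewicz map $\pi_{-1}(BG^{-V}) \to \KU_{-1}(BG^{-V})$.
\end{thm}

\begin{proof}
Using the transfer we may assume that $G$ is a $p$-group. Let $\nu$ be the $p$-adic valuation, and let $b$ and $w_1, \ldots, w_c \leq -1$ be provided by lemma \ref{exponents}. For $t \geq 0$, equation \ref{central} shows that the Adams--Novikov group $E_2^{s,t}$ of $BG^{-V}$ is killed by $p$ raised to the power
\[ b + \sum_{r=1}^c \nu(\lambda^{-t} - \lambda^{-w_r}) = b + c\,\nu(\lambda - 1) + \sum_{r=1}^c \nu(t - w_r). \]
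The sum of $\nu$ over $h$ consecutive positive integers less than $N$ is at most $h + \log_p N$. Taking $h = h(d+i)$, we conclude that $p^{O(h + \log d)}$ kills all of $\pi_i$ when $i \geq 0$, and kills the elements of positive filtration when $i = -1$. By theorem \ref{nilp} this proves {\bf (1)}.

\smallskip
\noindent
For {\bf (2)}, let $\alpha$ lie in the kernel and let $z \in \MU_{-1}(BG^{-V})$ be its Hurewicz image. It remains to prove that $z$ has order at most $p^{O(\log d)}$. The class $\alpha$ is torsion since $\dim V \geq 2$. Let $\mathfrak a$ be the annihilator of $z$. As $z$ is primitive, it defines an injection of comodules $\Sigma^{-1}\MU_*/\mathfrak a \to \MU_*(BG^{-V})$. This map stays injective after tensoring with $\KU_*$, by Landweber exactness \cite{La}. It also becomes zero, by our assumption on $\alpha$. Hence $\mathfrak a$ contains a homogeneous element $v$ whose Todd genus is a unit, and $z$ belongs to $\MU_*(BG^{-V})^{(v)}$.

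\smallskip
\noindent
Now $\zeta z = \lambda z$. By the second part of lemma \ref{exponents}, $z$ is killed by a bounded power of $p$ times a bounded number of factors $\lambda - \lambda^{-w}$, with $-d-|G| \leq w \leq -2$. Each factor has valuation $O(\log d)$.
\end{proof}

\section{From $\E_n$-maps to Frobenius congruences.} \label{frob}

\noindent
We begin by recalling some facts on power operations in $p$-adic K-theory (\cite{BMMS}, Chapter IX; \cite{Re}; \cite{Re2}). The $p$-completed K-homology of an extended power of a sphere is finitely generated and free over $\pi_*\KU_p$. It is even for $B\Sigma_j$.

\smallskip
\noindent
Let $A$ be a $p$-complete $\E_\infty$-$\KU_p$-algebra with $\pi_0 A$ torsion free. The rings $A^0(X)$ have a natural ring endomorphism $\varphi$ lifting Frobenius, which is the Adams operation $\psi^p$ when $A = \KU_p$. For a cyclic $p$-group $C$ one has $A^0(BC) = \pi_0 A \otimes R(C)$, so classes in this ring have characters. The character of the total power $P_j(z) \in A^0(B\Sigma_j)$ at a permutation $\sigma$ with cycles of lengths $p^{i_1}, \ldots, p^{i_r}$ is
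\begin{equation} \label{character}
P_j(z)(\sigma) = \varphi^{i_1}(z) \cdots \varphi^{i_r}(z).
\end{equation}
Rezk constructs an infinite loop map $\log : \GL_1 A \to \Omega^\infty A$ and computes it (\cite{Re}, Theorem 1.9). We only need the following case. If $A^0(X)$ is torsion free and $\xi^2 = 0$, then
\begin{equation} \label{log}
\log(1 + \xi) = \xi - \varphi(\xi)/p.
\end{equation}
This is stated for finite complexes, and follows for $X = S^2 \times BC$ by passing to the limit over skeleta.

\smallskip
\noindent
Finally, if $\gamma$ is a $j$-cycle, the K-theoretic Euler class of $\rb \otimes \C$ has character $j$ at $\gamma$, up to a unit. This is the formula $\prod (1 - \omega) = j$, where $\omega$ runs over the nontrivial $j$-th roots of unity.

\begin{thm} \label{congruence}
Let $A$ and $B$ be $p$-complete $\E_\infty$-$\KU_p$-algebras with torsion free $\pi_0$, and let $f : A \to B$ be a map of $\E_{2m}$-$\KU_p$-algebras, where $m \geq 1$. Then for all $z \in \pi_0 A$ and $a \geq 1$,
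\[ f(\varphi^a z) \equiv \varphi f(\varphi^{a-1} z) \mod p^{ma}. \]
\end{thm}

\begin{proof}
Let $\beta \in \widetilde{\KU}^0(S^2)$ be the Bott class, so that $\varphi(\beta) = p\beta$. The unit $1 + \beta z$ extends to an infinite loop map $QS^2 \to \GL_1 A$. The composite
\[ QS^2 \lra \GL_1 A \stackrel{f}{\lra} \GL_1 B \stackrel{\log}{\lra} \Omega^\infty B \]
is a $2m$-fold loop map. It deloops to a class $\kappa \in \widetilde{B}^{2m}(QS^N)$, where $N = 2m+2$.

\smallskip
\noindent
Let $C$ be cyclic of order $p^a$ with generator $\gamma$. Consider the diagonal followed by the sum:
\[ T : S^N \times BC \lra \big((S^N)^{\times C}\big)_{hC} \lra QS^N. \]
This map represents the $N$-fold suspension of the transfer $BC \to QS^0$. We regard $T^*\kappa$ as an element of $\widetilde{B}^0(S^2) \otimes R(C)$, and compute its character at $\gamma$ in two ways.

\smallskip
\noindent
On the one hand, $T^*\kappa = \log f(P_{p^a}(1+\beta z))$. By equation \ref{character}, the character of $P_{p^a}(1+\beta z)$ at an element of order $p^i$ is
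\[ (1 + p^i \beta \, \varphi^i z)^{p^{a-i}} = 1 + p^a \beta \, \varphi^i z. \]
Since $f$ is $\KU_p$-linear, it sends this total power to a class $1 + \xi$ with
\[ \xi(\gamma) = p^a \beta f(\varphi^a z), \qquad\qquad \xi(\gamma^p) = p^a \beta f(\varphi^{a-1}z). \]
The operation $\varphi$ acts on $R(C)$ as $\psi^p$, so $(\varphi \xi)(\gamma) = \varphi(\xi(\gamma^p))$. Equation \ref{log} now gives
\begin{equation} \label{value}
(T^*\kappa)(\gamma) = p^a \beta \, \big( f(\varphi^a z) - \varphi f(\varphi^{a-1} z) \big).
\end{equation}

\noindent
On the other hand, $(S^N)^{\times C}_+$ splits stably and equivariantly as the wedge of the smash powers $(S^N)^{\wedge I}$, over all subsets $I \subseteq C$. The empty subset contributes nothing to $T^*\kappa$ because $\kappa$ is reduced. The nonempty proper subsets have proper stabilizers, so they contribute transfers, whose characters vanish at $\gamma$. The subset $C$ contributes a multiple of the Euler class of $N\rb = (m+1)(\rb \otimes \C)$. Hence the left side of equation \ref{value} is divisible by $p^{a(m+1)}$, and the theorem follows.
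\end{proof}

\noindent
We now apply this congruence to the obstructions of Section \ref{review}. For the rest of this section, {\em bounded} and $O(\,\cdot\,)$ refer to constants that depend only on $p$ and $j$.

\begin{thm} \label{Kobs}
Let $j \geq 2$, $n = 2m+1$ and $k \geq m \geq 1$. Let $f : P \to F_{\leq j-1}$ be an $\E_n$-map sending $t$ to $x = p^k y$. Then the image of $o(f)$ under the Hurewicz map
\[ [\Sigma^{-1}Q_j(P), F_j] \lra [\Sigma^{-1}Q_j(P), \KU \otimes F_j] \]
is killed by $p^{O(\log n)}$.
\end{thm}

\begin{proof}
Let $E$ be the $p$-completion of $\KU \otimes F_j$. It is a finite sum of copies of $\KU_p$. Since $n$ is odd, the finite spectrum $Q_j(P)$ is rationally trivial, so completion does not change the target group. By lemma \ref{Y}, we may regard the class in question as an element
\[ o \in \widetilde{E}^1(Y_{h\Sigma_j}). \]
Let $\ell = 1 + p^2 j!$. The Adams operation $\psi^\ell$ of $\KU_p$ acts on $E$. It fixes $o$, because $o$ is a Hurewicz image. It acts trivially on $\pi_0 E$, which is dual to $\KU_p^0(B\Sigma_j)$.

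\smallskip
\noindent
Restrict to a Sylow $p$-subgroup and use equation \ref{burnside}. The element $\varepsilon_H$ vanishes in the representation ring unless $H$ is cyclic. So it is enough to show that $\varepsilon_C \, o \in \widetilde{E}^1(Y_{hC})$ is killed by $p^{O(\log n)}$, for each cyclic $p$-subgroup $C \subseteq \Sigma_j$. As a character, $\varepsilon_C$ is equal to $|C|$ on the generators of $C$, and is zero elsewhere.

\medskip
\noindent
{\bf The case where $C$ is not transitive:}

\noindent
Consider a real representation $V = \R^e \oplus V_0 \oplus V_1$ of $C$, decomposed as in the proof of lemma \ref{exponents}. The operation $\psi^\ell$ multiplies the Thom class of $V_1$ by a product of terms $1 + \chi + \cdots + \chi^{\ell-1}$, with $\chi$ nontrivial. Each of these is equal to $1$ on the generators of $C$. As before, $V_0$ may be removed at the cost of a bounded power of $p$. It follows that $\varepsilon_C \widetilde{E}^1((S^V)_{hC})$ is killed by $p^b$ if $e$ is even, and by $p^b(\psi^\ell - \ell^{(e-1)/2})$ if $e$ is odd, with $b$ bounded.

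\smallskip
\noindent
Apply this to the filtration of lemma \ref{Y}. The wedge summands that are not preserved by $C$ are killed by $\varepsilon_C$. Since $\rb^{\,C} \neq 0$, all the other summands, as well as $S^U$, have fixed spheres of dimension $e$ with $2 \leq e \leq nj$. So $\varepsilon_C \, o$ is killed by a bounded power of $p$ times a bounded number of nonzero factors $1 - \ell^{(e-1)/2}$. Each factor has valuation $O(\log n)$.

\medskip
\noindent
{\bf The case where $C$ is transitive:}

\noindent
Now $j = p^a$, and $C$ is generated by a $j$-cycle $\gamma$. Let $\mu$ be the partition into orbits of the subgroup of order $p$. Every non-discrete $C$-invariant partition is equal to $\mu$ or coarser. Thus none of the open strata of $Z$ outside $S^{W_\mu \oplus \rb}$ is preserved by $C$. The sphere $S(\rb)$ also has proper isotropy. It follows that the cofiber of the map
\[ S^W/S^{W_\mu} \lra (S^W/S^{W_\mu}) \wedge S^{\rb} \lra Y \]
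has a filtration of bounded length with quotients induced from proper subgroups. So we may replace $o$ by its pullback $o'$ to $(S^W/S^{W_\mu})_{hC}$.

\smallskip
\noindent
The representations $W = m(\rb \otimes \C)$ and $W_\mu$ are complex. Set $\Lambda = \pi_0 E \otimes R(C)$, and write $\mathrm{eu}$ for Euler classes. By the Thom isomorphism, the map
\[ \widetilde{E}^1((S^W/S^{W_\mu})_{hC}) \lra \widetilde{E}^1((S^W/S^0)_{hC}) = E^0(S(W)_{hC}) \]
is identified with
\begin{equation} \label{euler}
\Lambda/\mathrm{eu}(W - W_\mu) \xrightarrow{\ \mathrm{eu}(W_\mu) \ } \Lambda/\mathrm{eu}(W).
\end{equation}
Up to units, $\mathrm{eu}(W)(\gamma) = p^{ma}$ and $\mathrm{eu}(W_\mu)(\gamma) = p^{m(a-1)}$.

\smallskip
\noindent
Let us identify the image of $o'$ under the map \ref{euler}. Let $g \in E^0(S(U)/\Sigma_j)$ be the class of equation \ref{g}. The pullback of $o$ along $S^U/S^0 \to Y$ is a class on $S(U)/\Sigma_j$ that differs from $g$ by a constant. It vanishes at any point lying in $Z$. It is therefore $g - g(\mathrm{pt})$.

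\smallskip
\noindent
Let $B$ be the $p$-completion of $\KU \otimes F_{\leq j}$, and consider the $\E_n$-map
\[ F \lra P \stackrel{f}{\lra} F_{\leq j-1} \lra B_{\leq j-1}. \]
Its obstruction is the pullback of the torsion class $o$ to the torsion free group $E^1(Q_j(F))$, and so it is zero. Choose an extension $\tilde f : F \to B$. By construction \ref{cells} and equation \ref{QPF}, the class
\[ \Gamma = \tilde f(P_j(y)) \in E^0(B\Sigma_j) \]
agrees with $g$ after pulling both back to $S(U)_{h\Sigma_j}$. In particular $g(\mathrm{pt}) = x^j$, and the image of $o'$ under the map \ref{euler} is $\pm(\Gamma - x^j)$.

\smallskip
\noindent
In weights below $j$ the map $\tilde f$ factors through $P$. Hence $\tilde f(P_{j/p}(y))$ is the constant class $x^{j/p}$. Forget the gradings, and extend $\tilde f$ linearly to the $p$-completion of $\KU \otimes F$. Equation \ref{character} and theorem \ref{congruence} give
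\[ \Gamma(\gamma) = \tilde f(\varphi^a y) \equiv \varphi \tilde f(\varphi^{a-1} y) = \varphi(x^{j/p}) \mod p^{ma}. \]
Both $\varphi(x^{j/p})$ and $x^j$ are divisible by $p^{kp^{a-1}}$, and $kp^{a-1} \geq ma$. So $p^{ma}$ divides $(\Gamma - x^j)(\gamma)$.

\smallskip
\noindent
If $z \in \Lambda$ represents $o'$, we conclude that $z(\gamma)$ is divisible by $p^m$, which is a unit multiple of $\mathrm{eu}(W - W_\mu)(\gamma)$. The generators of $C$ are Galois conjugate, so $\varepsilon_C z$ depends only on $z(\gamma)$. Therefore $\varepsilon_C z$ is a multiple of $\mathrm{eu}(W - W_\mu)$, and $\varepsilon_C \, o' = 0$.
\end{proof}

\begin{remark} \label{units}
Suppose $x \in \pi_0\Sp$ is $\E_{2m}$-strict through weight $p^a$. Applying theorem \ref{congruence} to the composite $F \to P \to \KU_p[s]_{\leq p^a}$ shows that $x^{p^a} \equiv x^{p^{a-1}}$ modulo $p^{ma}$. For the unit $x = 1+p^k$ with $k \geq 2$, this forces $ma \leq k + a - 1$. So the unit that exhibits $\Sp/p^k$ as a Thom spectrum loses strictness as the weight grows. This is why we work with $p^k$ itself, and not with the Thom spectrum model of \cite{BhK}.
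\end{remark}

\section{Strict elements and the commutativity of Moore spectra.} \label{moore}

\noindent
We first combine the results of the last two sections.

\begin{lemma} \label{order}
For each $j \geq 2$ there is a function $\eta_j(n) = o(n)$ such that $p^{\eta_j(n)} o(f) = 0$ for every map $f$ as in theorem \ref{Kobs}.
\end{lemma}

\begin{proof}
Since $Y$ is finite and free, the norm identifies the dual of $Y_{h\Sigma_j}$ with $(DY)_{h\Sigma_j}$. Hence
\[ o(f) \in \pi_{-1}\big((DY)_{hG}\big), \qquad G = \Sigma_j \times \Sigma_j, \]
where the second factor comes from $F_j$ and acts trivially on $Y$. Dualizing lemma \ref{Y}, we obtain a map
\[ (DY)_{hG} \lra BG^{-U}. \]
Its fiber has a finite filtration whose quotients are sums of spectra $\Sigma^{-i}BH^{-V}$, with $H \subseteq G$, $1 \leq i < j$ and $1 \leq \dim V \leq nj$. The length of the filtration does not depend on $n$.

\smallskip
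\noindent
By theorem \ref{Kobs} and part {\bf (2)} of theorem \ref{Thom}, the image of $o(f)$ in $\pi_{-1}(BG^{-U})$ is killed by $p^{o(n)}$. The corresponding multiple of $o(f)$ lifts to $\pi_{-1}$ of the fiber. That group is built from subquotients of the groups $\pi_{i-1}(BH^{-V})$, so it is killed by $p^{o(n)}$ by part {\bf (1)} of theorem \ref{Thom}.
\end{proof}

\begin{thm} \label{strictthm}
For each $J$ there is a function $\delta_J(n) = o(n)$ such that $p^k y \in \pi_0 F_1$ is $\E_n$-strict through weight $J$ whenever
\[ k \geq \frac{n}{2} + \delta_J(n). \]
Consequently, under the same condition, $p^k z$ is $\E_n$-strict through weight $J$ for every graded $\E_\infty$-ring $R$ and every $z \in \pi_0 R_1$.
\end{thm}

\begin{proof}
It is enough to treat $n = 2m+1$ with $m \geq 1$. For a positive integer $q$, let $[q]$ be the $\E_\infty$-endomorphism of $F$ sending $y$ to $qy$. In weight $j$ it is the $j$-th extended power of the degree $q$ map of $\Sp$. Factor this degree $q$ map through $\Sp^{\oplus q}$, and decompose the extended power of $\Sp^{\oplus q}$ according to which summands occur. This gives
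\[ [q]_j = \sum_{r=1}^{j} \binom{q}{r} \, \theta_r, \]
for self maps $\theta_r$ of $F_j$ that do not depend on $q$. In particular, $[p^{c+j}]_j$ is divisible by $p^c$.

\smallskip
\noindent
We now induct on the weight. Any class is strict through weight $1$, so we may start with $p^m y$. Suppose that $f : P \to F_{\leq j-1}$ sends $t$ to $p^k y$, with $k \geq m$. Set $c = \eta_j(n)$. By naturality and lemma \ref{order},
\[ o([p^{c+j}] \circ f) = [p^{c+j}]_j \circ o(f) = 0. \]
So $p^{k+c+j}y$ is $\E_n$-strict through weight $j$. We therefore reach weight $J$ with
\[ k = m + \sum_{j=2}^J (\eta_j(n) + j) = \frac{n}{2} + o(n). \]
Larger values of $k$ are obtained by composing with $[p]$. The last assertion holds because $F$ is free.
\end{proof}

\noindent
To obtain honest $\E_n$-rings we must also deal with the weights above $J$. In a range of degrees this can be done by spending a small fraction of $k$ on the Adams filtration.

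\begin{lemma} \label{Adams}
Let $c, D \geq 1$. There is a graded $\E_\infty$-ring $R$, a class $z \in \pi_0 R_1$, and an $\E_\infty$-map from the underlying ring of $R$ to $\tau_{\leq D}\Sp_p$ sending $z$ to $p^c$, such that $R_j$ is concentrated in degree $0$ for $j > 2D/c$.
\end{lemma}

\begin{proof}
We use the d\'ecalage of the Adams resolution (compare \cite{GIKR}):
\[ \mathrm{Fil}^s = \Tot \, \tau_{\geq s}\big(H\F_p^{\otimes \bullet + 1}\big). \]
The Whitehead tower and totalization are lax symmetric monoidal. So this is a filtered $\E_\infty$-ring, and $\mathrm{Fil}^0$ is the $p$-complete sphere $\Sp_p$. The spectral sequence computing $\pi_* \mathrm{Fil}^s$ has as its $E_2$-term the part of the Adams $E_2$-term $\Ext^{r,t}$ with $t \geq s$. In particular $\mathrm{Fil}^s$ is connective.

\smallskip
\noindent
By Adams' vanishing theorem \cite{Ad}, \cite{Li}, we have $\Ext^{r,t} = 0$ for $0 < t-r < r$. Hence $\pi_i \mathrm{Fil}^s = 0$ for $0 < 2i < s$. The group $\pi_0(\mathrm{Fil}^0/\mathrm{Fil}^c)$ is built from the groups $\Ext^{r,r} = \F_p$ with $r < c$. It is thus killed by $p^c$, and so $p^c$ lifts to a class $z \in \pi_0 \mathrm{Fil}^c$. Now set $R_j = \tau_{\leq D}\mathrm{Fil}^{cj}$.
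\end{proof}

\noindent
We can now prove the existence part of the theorem stated in the introduction.

\begin{thm} \label{main}
Let $p$ be any prime. Fix real numbers $\epsilon, C > 0$ and an integer $J \geq 1$. For all sufficiently large $k$ and all $n \leq (2-\epsilon)k$, the spectrum $\tau_{\leq Ck}(\Sp/p^k)$ admits an $\E_n$-ring structure, and $\Sp/p^k$ admits an $\E_n$-structure through arity $J$.
\end{thm}

\begin{proof}
We may assume that $\epsilon < 1$, that $n = \lfloor (2-\epsilon)k \rfloor$ and that $J \geq 16C/\epsilon$. Set $c = \lfloor \epsilon k/4 \rfloor$ and $D = \lfloor Ck \rfloor$. For large $k$ we have
\[ J \geq 2D/c, \qquad\qquad k - c \geq \frac{n+1}{2} + \delta_J(n+1). \]
By theorem \ref{strictthm}, the class $p^k s$ in $\Sp[s]$ is $\E_{n+1}$-strict through weight $J$. Remark \ref{quotient} then gives the structure through arity $J$.

\smallskip
\noindent
Let $R$ and $z$ be as in lemma \ref{Adams}. Theorem \ref{strictthm} gives an $\E_{n+1}$-map $P \to R_{\leq J}$ sending $t$ to $p^{k-c}z$. For $j > J$, the obstruction to extending over weight $j$ lies in
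\[ \widetilde{H}^0\big(S((n+1)\rb)/\Sigma_j \, ; \, \pi_0 R_j\big). \]
This group is zero because the space is connected. Passing to the limit over $j$, we obtain an $\E_{n+1}$-map $P \to R$, and hence an $\E_{n+1}$-map
\[ \Sp[t] \lra \tau_{\leq D}\Sp_p, \qquad t \longmapsto p^k. \]
By remark \ref{quotient}, the cofiber $(\tau_{\leq D}\Sp_p)/p^k$ is a connective $\E_n$-ring. Its $D$-th Postnikov section is therefore an $\E_n$-ring, and this section is $\tau_{\leq D}(\Sp/p^k)$.
\end{proof}

\appendix

\section{The obstruction to an $\E_{2k+1}$-structure}

\noindent
{\bf Comparison with earlier work:}

\medskip
\noindent
The argument below applies the $p$-th power operation to the relation $p^k = 0$. This is a classical device in the study of nilpotence \cite{BMMS}. Hahn \cite{Ha} studies the effect of that relation on $\E_n$-algebras, and Burklund uses power operations in a similar way to limit the commutativity of other quotients (\cite{Bu}, Example 1.7). We include the details to show that the slope in theorem \ref{main} cannot be improved.

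\begin{thm} \label{upper}
Let $k \geq 1$ and $D \geq 2k(p-1)$. Then $\tau_{\leq D}(\Sp/p^k)$ admits no $\E_{2k+1}$-ring structure, and $\Sp/p^k$ admits no $\E_{2k+1}$-structure through arity $p$.
\end{thm}

\begin{proof}
Suppose that $A = \tau_{\leq D}(\Sp/p^k)$ is an $\E_{2k+1}$-ring. Its unit generates the cyclic group $\pi_0 A$, so it agrees with the usual map $\Sp \to A$ up to a unit of $\Z_{(p)}$. Let $X$ be the space of unordered configurations of $p$ points in $\R^{2k+1}$. The $p$-th power operation $\pi_0 A \to A^0(X)$ is natural for the unit map and preserves zero. Hence $P_p(p^k) \in \pi^0(B\Sigma_p)$ maps to zero in $A^0(X)$.

\smallskip
\noindent
The map $X \to B\Sigma_p$ is an isomorphism in mod $p$ homology through degree $2k(p-1)$. For odd $p$ this is a theorem of F. Cohen (\cite{CLM}, Part III, Section 5), and for $p=2$ we have $X \simeq \R P^{2k}$. Let $L$ be the $2k(p-1)$-skeleton of the infinite lens space $BC_p$. It follows that $L_+ \to (B\Sigma_p)_+$ factors stably through $X_+$. So $P_p(p^k)$ vanishes in $A^0(L)$. Since $\dim L \leq D$, it also vanishes in $(\Sp/p^k)^0(L)$. A structure through arity $p$ leads to the same conclusion, on applying the power operation to the class $p^k s$ of weight one.

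\smallskip
\noindent
As a $C_p$-set, the $p$-th power of a set with $p^k$ elements is
\[ P_p(p^k) = p^k + p^{k-1}(p^{k(p-1)} - 1)\,[C_p]. \]
Mapping to $\KU/p^k$, we find that $p^{k-1}([C_p] - p)$ is divisible by $p^k$ in $\widetilde{\KU}^0(L)$.

\smallskip
\noindent
Evaluation at a generator identifies the augmentation ideal of $R(C_p)$ with the ideal $\mathfrak p = (\omega - 1)$ of $\Z[\omega]$, where $\omega$ is a primitive $p$-th root of unity. One has $\widetilde{\KU}^0(L) = \mathfrak p/\mathfrak p^{k(p-1)+1}$ (see \cite{Ad2}, \cite{Ka}), and this group is killed by $p^k$. But $p^{k-1}([C_p] - p)$ corresponds to $-p^k$, which generates $\mathfrak p^{k(p-1)}$ and is therefore nonzero. This is a contradiction.
\end{proof}

\end{document}
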